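# Rigid Interfaces in Every Direction for Long-Range Quantum Ising Models

Claude

*Autonomous unpublished manuscript*

## Abstract

We study interfaces in the ground state of the transverse-field Ising ferromagnet on $\mathbb Z^d$, $d\ge2$, with couplings $J|x-y|^{-\alpha}$. For $d<\alpha<3(d-1)$ we prove that there is no quantum roughening. In every direction, rational or not, and for every transverse field below the critical one, Dobrushin boundary conditions on a slab produce an interface whose width is bounded uniformly in the direction and in the thickness of the slab. The range includes $2<\alpha<3$ in the plane and $3<\alpha<6$ in three dimensions. As a consequence, the model has uncountably many inequivalent pure ground states throughout its ordered phase. The proof is a multiscale analysis of the disagreement clusters of two copies of the path integral. It uses neither a small parameter nor reflection positivity.

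**Keywords:** quantum roughening, Dobrushin states, long-range Ising model, transverse field, multiscale analysis, Poisson point process, ground states.

## Introduction

When two phases coexist, one may ask whether they can do so in a single infinite-volume state, separated by an interface. Dobrushin [Do] proved in 1972 that this happens for the classical Ising model in dimension $d\ge3$ at low temperature, and van Beijeren [vB] gave another proof by correlation inequalities. The interface is then called *rigid*. It is called *rough* if its fluctuations grow with the volume, so that it disappears from every finite window.

The answer depends on the temperature and on the orientation. In $d=3$ the horizontal interface is expected to become rough before the critical temperature is reached, and Laslier and Lubetzky [LL] have shown that tilted interfaces have Gaussian free field fluctuations already at low temperature. For $d\ge4$, Jiang and Lang [JL] recently proved that the horizontal interface is rigid at every subcritical temperature.

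In a quantum system the question remains at zero temperature. Andreev and Parshin [AP] suggested that zero-point motion could roughen the surface of a crystal. Fisher and Weeks [FW] and Fradkin [Fr] argued in 1983 that this does not happen in three dimensions. The standard model for this problem is the transverse-field Ising model, given formally by
$$
H=-\sum_{\{x,y\}}J_{xy}\sigma^{(3)}_x\sigma^{(3)}_y-\Gamma\sum_x\sigma^{(1)}_x .
$$
It has a spontaneous magnetization $m^*(\Gamma)>0$ for $\Gamma$ below a critical value $\Gamma_c$. For nearest-neighbor couplings in $d=2$, a quantum roughening transition is expected strictly inside the ordered phase [Fr]. See [KT, PR] for recent numerical and field-theoretic work. Mias and Girvin [MG] argued, through an effective model for a dipolar magnet, that long-range forces can remove the roughening transition.

The rigorous constructions of quantum interface states that we know of are either perturbative or rest on an exact solution. Borgs, Chayes and Fröhlich [BCF] obtained Dobrushin states for small quantum perturbations of classical systems in $d\ge3$. Datta, Messager and Nachtergaele [DMN] treated two orientations in the Falicov–Kimball model at strong coupling. The XXZ ferromagnet has explicit diagonal interface ground states, reviewed in [KN]. For classical long-range Ising models, Cozzi, Dipierro and Valdinoci [CDV] constructed planelike minimizers in every direction, which corresponds to $\Gamma=0$. At positive temperature, Coquille, van Enter, Le Ny and Ruszel [CELR] showed the absence of Dobrushin states for isotropic power laws in the plane.

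None of these results says whether quantum fluctuations roughen an interface of arbitrary orientation, or what happens as $\Gamma$ approaches $\Gamma_c$. We answer both questions for a range of power laws.

**Theorem.** *Let $d\ge2$, $J>0$ and $J_{xy}=J|x-y|^{-\alpha}$ with $d<\alpha<3(d-1)$. For every $0<\Gamma<\Gamma_c$ the following hold.*

- *For every unit vector $\mathbf n\in\mathbb R^d$ there is a ground state $\omega$ such that, for all $\Gamma'\in(\Gamma,\Gamma_c)$ and $x\in\mathbb Z^d$,*
$$
\operatorname{sign}(\mathbf n\cdot x)\,\omega(\sigma^{(3)}_x)\ \ge\ m^*(\Gamma')-\frac{C}{\sqrt{\Gamma'-\Gamma}}\,(1+|\mathbf n\cdot x|)^{-\gamma}.
$$
*The constants $C,\gamma>0$ depend only on $d$, $\alpha$ and $J$.*
- *There are uncountably many pairwise inequivalent pure ground states.*

Theorem 3.1 and Corollary 3.5 give the precise statements. They allow arbitrary additional short-range ferromagnetic couplings, so the power-law tail may be as weak as one likes.

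The closest earlier work is [JL]. As there, we set an upper bound on fluctuations along the interface against the order in the bulk, and we use a generic external field to control the largest scale. The bound on fluctuations in [JL] is the infrared bound, which requires reflection symmetry along the interface. We replace it by Proposition 2.3, which holds in any external field and for any orientation. We also do not need a classification of the translation-invariant states.

**Section 1.** We define the model, recall its path representation, and prove two lemmas on its response to a field.

**Section 2.** After a heuristic argument for the exponent $3(d-1)$, we introduce the disagreement clusters and prove the multiscale variance bound.

**Section 3.** We prove rigidity and deduce the statement on pure ground states.

**Section 4.** We comment on what remains open.

## 1. The Quantum Ising Model

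### 1.1 Boundary conditions and ground states

Write $D=d-1$ and let $|x|$ be the supremum norm. The couplings are $J_{xy}=J(x-y)$, with $J(x)=J(-x)$ and $J(0)=0$. Throughout the paper we assume that, for some $a>0$, $\nu\in(0,1]$ and $d<\alpha<3D$,
$$
J(x)\ge a|x|^{-\alpha}\quad(x\neq0),\qquad\sum_x|x|^\nu J(x)<\infty. \tag{1.1}
$$
Put $\|J\|=\sum_xJ(x)$. We abbreviate $\sigma_x=\sigma_x^{(3)}$, and $\Gamma$ is always positive.

For a finite $\Lambda\subset\mathbb Z^d$ and $h\in\mathbb R^\Lambda$, let
$$
H_{\Lambda,h}=-\sum_{\{x,y\}\subset\Lambda}J_{xy}\sigma_x\sigma_y-\sum_{x\in\Lambda}h_x\sigma_x-\Gamma\sum_{x\in\Lambda}\sigma_x^{(1)} .
$$
By the Perron–Frobenius theorem, its lowest eigenvalue $E$ is simple and has a strictly positive unit eigenvector $\psi$. We write $\langle\cdot\rangle_{\Lambda,h}$ for this state and $\operatorname{Var}$ for the variance in it. First-order perturbation theory gives $\partial E/\partial h_x=-\langle\sigma_x\rangle$ and
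$$
\chi_{xy}:=\frac{\partial\langle\sigma_x\rangle}{\partial h_y}=2\big(\bar\sigma_x\psi,(H_{\Lambda,h}-E)^{-1}\bar\sigma_y\psi\big)=\chi_{yx},\qquad\bar\sigma_x=\sigma_x-\langle\sigma_x\rangle. \tag{1.2}
$$

It is convenient to treat boundary conditions as infinite fields. Let $g:\mathbb Z^d\to[-\infty,\infty]$ be finite exactly on a finite set $\Lambda$. We freeze the spin at each $y\notin\Lambda$ to $\operatorname{sign}g_y$, and on $\Lambda$ we take the ground state with
$$
h_x=g_x+\sum_{y\notin\Lambda}J_{xy}\operatorname{sign}g_y .
$$
This defines a state $\langle\cdot\rangle_g$ on the quasilocal algebra. The choice $g=0$ on $\Lambda$ and $g=+\infty$ elsewhere gives the plus state $\langle\cdot\rangle^+_\Lambda$, with Hamiltonian $H^+_\Lambda$.

A state $\omega$ of the infinite system is a *ground state* if $\omega(A^*[H,A])\ge0$ for every local $A$, where $[H,A]$ is a norm-convergent sum. The state $\langle\cdot\rangle_g$ satisfies this inequality whenever $g$ vanishes on the support of $A$. Hence weak\* limits of such states are ground states, provided the sets $\{g=0\}$ exhaust $\mathbb Z^d$.

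### 1.2 The random representation

The facts recalled here are standard; see [AKlN, Bj, Io]. Under a reference measure, let $(\sigma_x(t))_{t\in[-T,T]}$, $x\in\Lambda$, be independent $\pm1$-valued paths that start uniformly and flip at rate $\Gamma$. Let $\mathbb P_T$ be the probability measure with density proportional to
$$
\exp\int_{-T}^T\Big(\sum_{\{x,y\}\subset\Lambda}J_{xy}\sigma_x(t)\sigma_y(t)+\sum_{x\in\Lambda}h_x\sigma_x(t)\Big)dt. \tag{1.3}
$$
By the Feynman–Kac formula, for real functions $F,G$ of the spins,
$$
\lim_{T\to\infty}\mathbb E_T\big[F(\sigma(0))G(\sigma(t))\big]=\big(F\psi,e^{-|t|(H_{\Lambda,h}-E)}G\psi\big). \tag{1.4}
$$
Discretizing time exhibits $\mathbb P_T$ as a limit of classical ferromagnets, from which it inherits two properties.

- **(FKG)** The measure $\mathbb P_T$ is stochastically increasing in $h$. Also, $g\le g'$ implies $\langle\sigma_x\rangle_g\le\langle\sigma_x\rangle_{g'}$, infinite values included.
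- **(GKS)** For arbitrary nonnegative couplings and fields, $\langle\sigma_x\rangle$ is nonnegative and nondecreasing in each of them, and $\langle\sigma_x\sigma_y\rangle\ge\langle\sigma_x\rangle\langle\sigma_y\rangle$.

In particular, $\langle\sigma_0\rangle^+_\Lambda$ decreases to a limit $m^*(\Gamma)$ as $\Lambda\uparrow\mathbb Z^d$. Replacing $J$ by $\theta J$ has the same effect on the plus state as replacing $\Gamma$ by $\Gamma/\theta$, so $m^*$ is nonincreasing. We set $\Gamma_c=\sup\{\Gamma:m^*(\Gamma)>0\}$. The usual comparisons, with the nearest-neighbor chain and with subcritical space-time percolation, give $0<\Gamma_c<\infty$.

For $A\subset\Lambda$ let $M_A=|A|^{-1}\sum_{x\in A}\sigma_x$. The first lemma is a double-commutator estimate of the kind used in [DLS]. Its first part says that $M_A$ needs a time of order $|A|$ to change.

**Lemma 1.1.** *For any $\Lambda$, $h$ and $A\subset\Lambda$ with $|A|=N$,*
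$$
\lim_{T\to\infty}\mathbb E_T\big[(M_A(t)-M_A(0))^2\big]\le\frac{4\Gamma|t|}N,\qquad\operatorname{Var}(M_A)^2\le\frac{\Gamma}{N^3}\sum_{x,y\in A}\chi_{xy}.
$$

*Proof.* Let $\mu$ be the spectral measure of $H_{\Lambda,h}-E$ in the vector $(M_A-\langle M_A\rangle)\psi$. It is carried by $(0,\infty)$ and has mass $\operatorname{Var}(M_A)$. Since $[\sigma_x,[\sigma_x^{(1)},\sigma_x]]=-4\sigma_x^{(1)}$,
$$
\int\varepsilon\,d\mu(\varepsilon)=\tfrac12\big\langle[M_A,[H_{\Lambda,h},M_A]]\big\rangle=\frac{2\Gamma}{N^2}\sum_{x\in A}\langle\sigma_x^{(1)}\rangle\le\frac{2\Gamma}N .
$$
By (1.4), the limit in the statement equals $2\int(1-e^{-|t|\varepsilon})\,d\mu$, which gives the first bound. By (1.2), $\int\varepsilon^{-1}d\mu=\frac1{2N^2}\sum_{x,y\in A}\chi_{xy}$. The second bound follows from the Cauchy–Schwarz inequality. ∎

The second lemma says that neighboring sites respond comparably to an increase of the field.

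**Lemma 1.2.** *For each $R>0$ there is $c=c(R,\Gamma,J)\in(0,1]$ with the following property. If $x,y\in\Lambda$, $|x-y|=1$, $h\ge h'$ and $\|h\|_\infty,\|h'\|_\infty\le R$, then*
$$
\langle\sigma_x\rangle_{\Lambda,h}-\langle\sigma_x\rangle_{\Lambda,h'}\ \ge\ c\,\big(\langle\sigma_y\rangle_{\Lambda,h}-\langle\sigma_y\rangle_{\Lambda,h'}\big)\ \ge\ 0 .
$$
*In particular, $\chi_{xz}\ge c\chi_{yz}\ge0$ for all $z\in\Lambda$ whenever $\|h\|_\infty<R$.*

*Proof.* Consider first a single path with weight $\exp\int f(t)\sigma(t)\,dt$, where $f$ is a step function with $|f|\le R':=R+\|J\|$. Let $r(t)$ be the ratio of the partition functions on $[t,T]$ with initial values $+1$ and $-1$. Then $r(T)=1$ and
$$
-r'=\Gamma(1-r^2)+2fr .
$$
Put $r_*=1+2R'/\Gamma$. The right side is negative at $r=r_*$, so $r\le r_*$. By symmetry, $r\ge1/r_*$. The same bounds hold for the partition functions on $[-T,t]$. The ratio of the probabilities of $\sigma(0)=+1$ and $\sigma(0)=-1$ therefore lies in $[r_*^{-2},r_*^2]$, and the variance $v$ of $\sigma(0)$ is at least $r_*^{-2}$.

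The path is a Markov chain with flip rates $\Gamma r(t)$ and $\Gamma/r(t)$. Hence all its two-time covariances are nonnegative, and for $0\le t\le1\le T$,
$$
\operatorname{Cov}(\sigma(0),\sigma(t))=v\exp\Big(-\Gamma\int_0^t(r+r^{-1})\Big)\ge c_0:=r_*^{-2}e^{-2\Gamma r_*}.
$$
Interpolating linearly between two such fields $f\ge\tilde f$, we find that the corresponding means of $\sigma(0)$ differ by at least $c_0\int_0^1(f-\tilde f)\,dt$.

Now let $\mathbb E_T$ and $\mathbb E'_T$ correspond to $h$ and $h'$. Let $\varphi$ and $\varphi'$ be the respective conditional means of $\sigma_x(0)$ given the paths at all other sites. Then $\varphi\ge\varphi'$. Since $J_{xy}\ge a$, the function $\varphi'-c\int_0^1\sigma_y(t)\,dt$ is increasing for $c=\min\{1,ac_0\}$. By (FKG),
$$
\mathbb E_T\sigma_x(0)-\mathbb E'_T\sigma_x(0)\ \ge\ \mathbb E_T\varphi'-\mathbb E'_T\varphi'\ \ge\ c\int_0^1\big(\mathbb E_T\sigma_y(t)-\mathbb E'_T\sigma_y(t)\big)dt\ \ge\ 0 .
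$$
Let $T\to\infty$ and use (1.4). The statement on $\chi$ follows by differentiation. ∎

## 2. Multiscale Analysis of Disagreement Clusters

We begin with a heuristic argument, which is not used in the proofs. A piece of interface of side $L$ contains $N=L^D$ sites. Displacing it by one lattice unit costs an energy of order $N^2L^{-\alpha}$ from the bonds of length about $L$ alone. By Lemma 1.1, the piece has an effective mass of order at least $N/\Gamma$. An oscillator with this stiffness and this mass has a mean square zero-point displacement of order
$$
\Big(\frac{\Gamma}{N^3L^{-\alpha}}\Big)^{1/2}=\Gamma^{1/2}L^{-(3D-\alpha)/2}.
$$
This is summable over dyadic scales exactly when $\alpha<3D$. The same ratio appears in Lemma 2.2 below, without any need to define the position of the interface.

In this section $\Lambda$ is finite and $h\in\mathbb R^\Lambda$ is arbitrary.

### 2.1 The clusters

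The following construction combines duplicated variables [Le] with the Edwards–Sokal coupling [ES]. For classical systems it appears in [CMR] and, as cluster swapping, in [Sh].

Let $\sigma,\sigma'$ be independent with law $\mathbb P_T$, and set
$$
s=\tfrac12(\sigma+\sigma'),\qquad\tau=\tfrac12(\sigma-\sigma').
$$
A *segment* is a set $\{x\}\times I$, where $I$ is a maximal interval on which $s_x=0$. Almost surely there are finitely many segments and no two flips are simultaneous. Thus $\tau$ is constant and equal to $\pm1$ on each segment, and it vanishes elsewhere.

Given $(\sigma,\sigma')$, let $\xi$ be a Poisson process of *bridges* $(\{x,y\},t)$ with intensity
$$
4J_{xy}\,\mathbf 1\{\tau_x(t)=\tau_y(t)\ne0\}\,dt .
$$
A bridge joins the segments containing $(x,t)$ and $(y,t)$. The resulting connected components are the *clusters*. They are determined by $(s,\xi)$. We keep the notation $\mathbb E_T$ on the enlarged space. For a cluster $\mathcal C$ and $A\subset\Lambda$, put
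$$
w^A_{\mathcal C}(t)=\frac{|\{x\in A:(x,t)\in\mathcal C\}|}{|A|}.
$$

**Lemma 2.1.** *Given $(s,\xi)$, the values of $\tau$ on the clusters are independent uniform signs. Consequently,*
$$
\lim_{T\to\infty}\mathbb E_T\sum_{\mathcal C}w^A_{\mathcal C}(0)^2=\tfrac12\operatorname{Var}(M_A),\qquad\lim_{T\to\infty}\mathbb E_T\sum_{\mathcal C}\big(w^A_{\mathcal C}(t)-w^A_{\mathcal C}(0)\big)^2\le\frac{2\Gamma|t|}{|A|}. \tag{2.1}
$$

*Proof.* Under the product of the reference measures, the signs of the segments given $s$ are independent and uniform. The exponents (1.3) of the two copies add up to
$$
\int\Big(2\sum_{\{x,y\}}J_{xy}(s_xs_y+\tau_x\tau_y)+2\sum_xh_xs_x\Big)dt .
$$
Given $s$, the signs therefore have weight proportional to
$$
\exp\int\sum_{\{x,y\}}4J_{xy}\mathbf 1\{\tau_x=\tau_y\ne0\}\,dt .
$$
This factor cancels the normalization of the Poisson process $\xi$. The joint weight of $(\tau,\xi)$ then depends on $\tau$ only through the constraint that bridges join equal signs, which proves the first claim.

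We have $\frac12(M_A(t)-M'_A(t))=\sum_{\mathcal C}\tau_{\mathcal C}\,w^A_{\mathcal C}(t)$, where $M_A'$ refers to $\sigma'$. The two expectations in (2.1) are thus one half of the $\mathbb P_T$-variances of $M_A(0)$ and of $M_A(t)-M_A(0)$. Apply (1.4) and Lemma 1.1. ∎

### 2.2 Bounds on the second largest cluster

Let $w_1(A)\ge w_2(A)$ be the two largest of the numbers $w^A_{\mathcal C}(0)$, with the value zero if there are not enough clusters.

Two large clusters cannot both shrink quickly, by (2.1), so they have many opportunities to be joined by a bridge. We turn this into an estimate by a fluctuation argument in the spirit of Aizenman, Kesten and Newman [AKeN]. Hutchcroft [Hu] has used their method for long-range models.

**Lemma 2.2.** *Let $A\subset\Lambda$, $N=|A|\ge2$ and $J_A=\min\{J_{xy}:x,y\in A,\ x\ne y\}$. Then*
$$
\limsup_{T\to\infty}\mathbb E_T\,w_2(A)\le2\Big(\frac{\Gamma}{J_AN^3}\Big)^{1/12}.
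$$

*Proof.* Fix $t_0>0$ and let $T>t_0$. Let $\mathcal C_1,\mathcal C_2$ be the clusters realizing $w_1(A)$ and $w_2(A)$, with ties broken by a rule depending only on $(s,\xi)$. A missing cluster is taken to be empty. Write $v_i(t)=w^A_{\mathcal C_i}(t)$ and $\Phi=v_1(0)\in[0,1]$.

Mark each bridge $(\{x,y\},t)$ with $x,y\in A$ and $t\in[0,t_0]$ independently with probability $J_A/J_{xy}$. Given $(\sigma,\sigma')$, the marked bridges form a Poisson process independent of the unmarked ones. Their number $Z$ has conditional mean and variance $\zeta\le2J_AN^2t_0$. Therefore
$$
\mathbb E_T[(Z-\zeta)\Phi]=\mathbb E_T\big[(Z-\zeta)(\Phi-\tfrac12)\big]\le\tfrac12\sqrt{2J_AN^2t_0}. \tag{2.2}
$$

Recall the Mecke formula [LP, Theorem 4.1]: a Poisson process $\Pi$ with intensity $\mu$ satisfies $\mathbb E\sum_{e\in\Pi}F(\Pi)=\int\mathbb EF(\Pi+\delta_e)\,\mu(de)$ for $F\ge0$. Let $\Delta_{x,y,t}\Phi\ge0$ be the increase of $\Phi$ when the bridge $(\{x,y\},t)$ is added. Applied to the marked bridges, the formula gives
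$$
\mathbb E_T[(Z-\zeta)\Phi]=4J_A\int_0^{t_0}\sum_{\{x,y\}\subset A}\mathbb E_T\big[\mathbf 1\{\tau_x(t)=\tau_y(t)\neq0\}\,\Delta_{x,y,t}\Phi\big]\,dt .
$$
Keep only the $N^2v_1(t)v_2(t)$ pairs with one end in $\mathcal C_1$ and the other in $\mathcal C_2$. For each of them $\Delta_{x,y,t}\Phi=v_2(0)$. By Lemma 2.1, the two signs agree with conditional probability $1/2$ given $(s,\xi)$. Comparing with (2.2), we obtain
$$
\frac1{t_0}\int_0^{t_0}\mathbb E_T\big[v_1(t)v_2(t)v_2(0)\big]\,dt\le(8J_AN^2t_0)^{-1/2}. \tag{2.3}
$$

All the $v_i$ lie in $[0,1]$ and $v_2(0)\le v_1(0)$. Hence
$$
v_2(0)^3\le v_1(t)v_2(t)v_2(0)+\Big(2\sum_{\mathcal C}\big(w_{\mathcal C}^A(t)-w_{\mathcal C}^A(0)\big)^2\Big)^{1/2}.
$$
Average over $t\in[0,t_0]$ and use (2.3), (2.1) and bounded convergence:
$$
\limsup_{T\to\infty}\mathbb E_T\,w_2(A)^3\le(8J_AN^2t_0)^{-1/2}+2(\Gamma t_0/N)^{1/2}.
$$
For $t_0=(\Gamma J_AN)^{-1/2}$ the right side is at most $3\,(\Gamma/(J_AN^3))^{1/4}$. Jensen's inequality finishes the proof. ∎

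### 2.3 Variance bounds

Let $\pi x=(x_1,\dots,x_D)$. Fix a *slope* $u\in[-1,1]^D$ and define the height and the *layers* by
$$
\ell(x)=x_d-u\cdot\pi x,\qquad\Sigma_j=\{x\in\mathbb Z^d:j\le\ell(x)<j+1\},\quad j\in\mathbb Z.
$$
The map $\pi$ is a bijection from each layer to $\mathbb Z^D$, and $\Sigma_j+e_d=\Sigma_{j+1}$. For $n\ge1$ let
$$
Q_n=\{-2^{n-1},\dots,2^{n-1}-1\}^D,\qquad\Sigma_{j,n}=\Sigma_j\cap\pi^{-1}Q_n .
$$
For $0\le k\le n$, tile $Q_n$ by cubes of side $2^k$. Their preimages in $\Sigma_{j,n}$ are its *$k$-blocks*. A $k$-block $B$ has diameter at most $D2^k$, so
$$
|B|=2^{Dk},\qquad J_{xy}\ge a(D2^k)^{-\alpha}\quad\text{for distinct }x,y\in B. \tag{2.4}
$$
We write $\operatorname{Av}_B$ for the arithmetic mean over the $k$-blocks of the set under consideration. Put $\kappa=(3D-\alpha)/12>0$.

We now follow the largest cluster from one scale to the next, as is done for long-range percolation in [NS, Be].

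**Proposition 2.3.** *There is $C_1=C_1(d,\alpha,a)$ such that, for every slope, every finite $\Lambda\supset\Sigma_{j,n}$, every $h\in\mathbb R^\Lambda$ and every $k\le n$, the $k$-blocks of $\Sigma_{j,n}$ satisfy*
$$
\operatorname{Av}_B\operatorname{Var}(M_B)\le\sqrt{2\operatorname{Var}(M_{\Sigma_{j,n}})}+C_1\Gamma^{1/12}2^{-\kappa k}.
$$

*Proof.* An $i$-block $A$ is the union of $2^D$ blocks $A'$ of level $i-1$. Select in each $A'$ a cluster realizing $w_1(A')$. The selected clusters that coincide with the largest cluster of $A$ occupy, in their respective blocks, at most $w_1(A)|A|$ sites in total. Each of the others occupies at most $w_2(A)|A|$ sites. Hence
$$
2^{-D}\sum_{A'}w_1(A')\le w_1(A)+2^Dw_2(A).
$$
Average over $A$ and iterate from $i=k+1$ to $i=n$. Lemma 2.2 and (2.4) give
$$
\limsup_{T\to\infty}\mathbb E_T\operatorname{Av}_Bw_1(B)\le\limsup_{T\to\infty}\mathbb E_Tw_1(\Sigma_{j,n})+2^{D+1}\Big(\frac{\Gamma D^\alpha}a\Big)^{1/12}\sum_{i>k}2^{-\kappa i}.
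$$
For every $A$ we have $w_1(A)^2\le\sum_{\mathcal C}w^A_{\mathcal C}(0)^2\le w_1(A)$. By (2.1), the left side is therefore at least $\frac12\operatorname{Av}_B\operatorname{Var}(M_B)$, and the first term on the right is at most $(\frac12\operatorname{Var}(M_{\Sigma_{j,n}}))^{1/2}$. ∎

## 3. Rigidity of the Interface

The *Dobrushin boundary condition* of slope $u$ is $\eta_x=+1$ if $\ell(x)\ge0$ and $\eta_x=-1$ otherwise. For an integer $K\ge1$, consider the slab and the boxes
$$
S_K=\{x:-K\le\ell(x)<K\},\qquad\Lambda_{K,n}=S_K\cap\pi^{-1}Q_n .
$$
Take the ground state in $\Lambda_{K,n}$ with the outside spins frozen to $\eta$. We call its weak\* limit points as $n\to\infty$ *slab states*. A *Dobrushin state* is a weak\* limit point of slab states as $K\to\infty$. Both exist by compactness, and Dobrushin states are ground states by Section 1.1.

**Theorem 3.1.** *Assume (1.1). There are $C,\gamma>0$, depending only on $d$ and the couplings, with the following property. For all $0<\Gamma<\Gamma'<\Gamma_c$, all $u\in[-1,1]^D$ and all $K\ge1$, every slab state $\omega$ at transverse field $\Gamma$ satisfies*
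$$
\eta_x\,\omega(\sigma_x)\ge m^*(\Gamma')-\frac{C}{\sqrt{\Gamma'-\Gamma}}\,(1+|\ell(x)|)^{-\gamma}\qquad\text{for all }x\in\mathbb Z^d. \tag{3.1}
$$
*The same bound holds for every Dobrushin state. One can take $\gamma=\nu\kappa/(2(\alpha-D+\kappa))$.*

Hypothesis (1.1) is preserved by permutations and reflections of the coordinates. These bring any direction $\mathbf n$ to a positive multiple of $(-u,1)$ with $u\in[-1,1]^D$, so Theorem 3.1 covers all directions.

### 3.1 Order inside the blocks

We first show that the squared magnetization of a typical block is large, whatever the boundary condition. Let
$$
b(V)=\sum_{x\in V,\ y\notin V}J_{xy}.
$$

**Proposition 3.2.** *Let $V$ be a finite disjoint union of $k$-blocks, and let $\rho=\langle\cdot\rangle_g$ with $g=0$ on $V$. For every $\Gamma'>\Gamma$,*
$$
\operatorname{Av}_B\rho(M_B^2)\ge m^*(\Gamma')^2-\frac{8D^\alpha}{a}\,\frac{\Gamma'}{\Gamma'-\Gamma}\,2^{(\alpha-D)k}\,\frac{b(V)}{|V|}.
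$$

*Proof.* Write $E(\cdot)$ for the lowest eigenvalue. The Hamiltonian defining $\rho$ has the form $H_V^++H_{\rm out}+U$, where $H_{\rm out}$ acts only on spins outside $V$ and $\|U\|\le2b(V)$. Its lowest eigenvalue is at most $E(H_V^+)+E(H_{\rm out})+2b(V)$. It is also at least $\rho(H_V^+)+E(H_{\rm out})-2b(V)$. Thus
$$
\rho(H_V^+)\le E(H_V^+)+4b(V). \tag{3.2}
$$

Put
$$
\theta=\Gamma/\Gamma',\qquad P=\sum_B|B|M_B^2,\qquad\varepsilon=\tfrac12(1-\theta)\,2^{Dk}\,a(D2^k)^{-\alpha}.
$$
Up to a constant, adding $\varepsilon P$ to $H_V^+$ lowers each coupling inside a block by $2\varepsilon/|B|$. By (2.4), all couplings remain at least $\theta J_{xy}$. Let $\langle\cdot\rangle_\varepsilon$ be the ground state of $H_V^++\varepsilon P$. By (GKS), its magnetizations are at least those of the plus state with couplings $\theta J$, and hence at least $m^*(\Gamma')$. A second use of (GKS) gives $\langle P\rangle_\varepsilon\ge|V|m^*(\Gamma')^2$. Therefore
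$$
\rho(H_V^++\varepsilon P)\ge\langle H_V^++\varepsilon P\rangle_\varepsilon\ge E(H_V^+)+\varepsilon|V|m^*(\Gamma')^2 .
$$
Subtract (3.2) and divide by $\varepsilon|V|$. ∎

### 3.2 Comparison states in the slab

Let $g:\mathbb Z^d\to[-\infty,\infty]$ be arbitrary. For a finite set $\Delta$, obtain $g^{\Delta,\pm}$ by replacing the finite values of $g$ outside $\Delta$ with $\pm\infty$. By (FKG), the limits
$$
m^\pm(g;x)=\lim_{\Delta\uparrow\mathbb Z^d}\langle\sigma_x\rangle_{g^{\Delta,\pm}}
$$
exist, decreasingly for $+$ and increasingly for $-$. They are nondecreasing in $g$, and $m^-\le m^+$.

Fix $u$ and $K$, and write $\Lambda_n=\Lambda_{K,n}$. For $\lambda\in[0,1]$ define
$$
g_\lambda(x)=\begin{cases}+\infty,&\ell(x)\ge K,\\ \lambda,&K-1\le\ell(x)<K,\\ 0,&-K\le\ell(x)<K-1,\\ -\infty,&\ell(x)<-K.\end{cases}
$$
Let $m^\pm(x)=m^\pm(g_0;x)$. By (FKG), every slab state satisfies
$$
m^-(x)\le\omega(\sigma_x)\le m^+(x). \tag{3.3}
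$$

Part (i) of the next lemma is the analogue of the Birkhoff property of planelike minimizers [CDV].

**Lemma 3.3.** *(i) If $\ell(x)\le\ell(y)$, then $m^\pm(x)\le m^\pm(y)$.*

*(ii) For all $x$, we have $-m^+(-x)\le m^-(x)\le-m^+(-x-e_d)$.*

*Proof.* The field $g_0$ is a nondecreasing function of $\ell$, so $g_0(x+\cdot)\le g_0(y+\cdot)$ in case (i). Translation invariance of $J$ gives the claim.

For (ii), put $\tilde g(x)=-g_0(-x)$. This field equals $+\infty$ for $\ell>K$, equals $-\infty$ for $\ell\le-K$, and vanishes otherwise. Hence $\tilde g\le g_0\le\tilde g(\cdot+e_d)$, and so
$$
m^-(\tilde g;x)\le m^-(x)\le m^-(\tilde g;x+e_d).
$$
The global spin flip and the symmetry $J(x)=J(-x)$ give $m^-(\tilde g;x)=-m^+(-x)$. ∎

We now choose the field $\lambda$ on the top layer so that the lateral boundary has little influence and whole layers do not fluctuate. This is a version of the convexity argument of Lebowitz and Martin-Löf [LM].

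**Lemma 3.4.** *There are $\lambda_n\in[0,1]$ and functions $\delta_n:\Lambda_n\to[0,2]$ such that the states $\rho_n$ defined by the fields $g_{\lambda_n}^{\Lambda_n,+}$ satisfy:*

*(i) $m^+(x)\le\rho_n(\sigma_x)\le m^-(x+e_d)+\delta_n(x)$ for all $x\in\Lambda_n$;*

*(ii) $2^{-Dn}\sum_{x\in\Lambda_n}\delta_n(x)\to0$ as $n\to\infty$;*

*(iii) $\operatorname{Var}_{\rho_n}(M_{\Sigma_{j,n}})\to0$ as $n\to\infty$, for each $-K\le j<K$.*

*Proof.* Let $N=2^{Dn}$ and let $\Sigma=\Sigma_{K-1,n}$ be the top layer. Denote by $H^\pm_\lambda$, $E^\pm(\lambda)$ and $\langle\cdot\rangle^\pm_\lambda$ the Hamiltonian, energy and state in $\Lambda_n$ associated with $g_\lambda^{\Lambda_n,\pm}$. By dominated convergence,
$$
\|H^+_\lambda-H^-_\lambda\|\le2\sum_{x\in\Lambda_n,\ y\in S_K\setminus\Lambda_n}J_{xy}\le4KN\sum_zJ(z)\min\{1,D|z|2^{-n}\}=:N\epsilon_n,\qquad\epsilon_n\to0 .
$$
Put $\delta_{n,\lambda}(x)=\langle\sigma_x\rangle^+_\lambda-\langle\sigma_x\rangle^-_\lambda\ge0$, and let $\chi^\lambda\ge0$ be the matrix (1.2) of the state $\langle\cdot\rangle_\lambda^+$. Since $dE^\pm/d\lambda=-\sum_{x\in\Sigma}\langle\sigma_x\rangle^\pm_\lambda$,
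$$
\int_0^1\sum_{x\in\Sigma}\delta_{n,\lambda}(x)\,d\lambda=E^+(0)-E^-(0)-E^+(1)+E^-(1)\le2N\epsilon_n .
$$
Similarly,
$$
\int_0^1\sum_{x,y\in\Sigma}\chi^\lambda_{xy}\,d\lambda=\sum_{x\in\Sigma}\big(\langle\sigma_x\rangle_1^+-\langle\sigma_x\rangle^+_0\big)\le2N .
$$
By Markov's inequality there is $\lambda_n\in[0,1]$ at which the two integrands are at most $6N\epsilon_n$ and $6N$, respectively. Set $\delta_n=\delta_{n,\lambda_n}$ and $\chi=\chi^{\lambda_n}$.

For $x\in\Lambda_n$, let $\hat x\in\Sigma$ be the top site of its vertical column. It is fewer than $2K$ steps away from $x$. All the fields $h$ involved are bounded by $1+\|J\|$. Lemma 1.2 with $R=2+\|J\|$, together with the symmetry of $\chi$, gives
$$
\delta_n(x)\le c^{-2K}\delta_n(\hat x),\qquad\chi_{xy}\le c^{-4K}\chi_{\hat x\hat y},
$$
where $c$ does not depend on $n$. The first inequality proves (ii). The second, combined with Lemma 1.1, gives $\operatorname{Var}_{\rho_n}(M_{\Sigma_{j,n}})^2\le6\Gamma c^{-4K}N^{-2}$, which proves (iii).

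Finally, $g_0\le g_\lambda\le g_0(\cdot+e_d)$. Hence
$$
m^+(x)\le\langle\sigma_x\rangle^+_{\lambda_n},\qquad\langle\sigma_x\rangle^-_{\lambda_n}\le m^-(g_{\lambda_n};x)\le m^-(x+e_d),
$$
which proves (i). ∎

The rates in (ii) and (iii) depend on $K$. This does not matter, because we let $n\to\infty$ first.

### 3.3 Proof of the main results

*Proof of Theorem 3.1.* Put $p_j=m^+(je_d)$ and $q_j=m^-(je_d)$. Both sequences are nondecreasing, and $q_j\le p_j$. By Lemmas 3.3(i) and 3.4(i),
$$
p_j\le\rho_n(\sigma_x)\le q_{j+2}+\delta_n(x)\qquad\text{for }x\in\Sigma_{j,n},\ -K\le j<K. \tag{3.4}
$$

*Step 1: the magnetization changes sign near the middle of the slab.* Average (3.4) over $\Sigma_{-1,n}$ and let $n\to\infty$. This gives $q_1\ge p_{-1}$. Lemma 3.3(ii) gives $q_1\ge-p_{-1}$. Hence $q_1\ge0$, and
$$
p_j\ge q_j\ge0\qquad\text{for all }j\ge1. \tag{3.5}
$$

*Step 2: a lower bound on $q_j$.* Below, $C$ denotes constants that depend only on $d$ and the couplings. We claim that, for every integer $W\ge1$,
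$$
q_{W+2}^2\ge m^*(\Gamma')^2-\frac{C}{\Gamma'-\Gamma}\,W^{-2\gamma}. \tag{3.6}
$$
If $W+2\ge K$, then $q_{W+2}=1$ and there is nothing to prove. Otherwise let $V_n=\bigcup_{j=1}^W\Sigma_{j,n}$. This set lies in $\Lambda_n$ and avoids the top layer. Fix $k\ge0$ and divide $V_n$ into $k$-blocks.

By (3.4) and (3.5), each block satisfies $0\le\rho_n(M_B)\le q_{W+2}+|B|^{-1}\sum_{x\in B}\delta_n(x)$. Lemma 3.4(ii) then gives
$$
\limsup_{n\to\infty}\operatorname{Av}_B\rho_n(M_B)^2\le q_{W+2}^2 .
$$
Proposition 2.3 and Lemma 3.4(iii), applied in each layer, bound the variances. Adding the two bounds, we get
$$
\limsup_{n\to\infty}\operatorname{Av}_B\rho_n(M_B^2)\le q_{W+2}^2+C_1\Gamma^{1/12}2^{-\kappa k}. \tag{3.7}
$$

To bound the same quantity from below, we estimate $b(V_n)$. A translation by $z\ne0$ changes the layer index by at most $d|z|+1\le2d|z|$. For fixed $z$, the fraction of columns that it moves out of $Q_n$ tends to zero. By dominated convergence and (1.1),
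$$
\limsup_{n\to\infty}\frac{b(V_n)}{|V_n|}\le\sum_zJ(z)\min\Big\{1,\frac{2d|z|}W\Big\}\le CW^{-\nu}.
$$
Combine Proposition 3.2 with (3.7). Since $\Gamma<\Gamma'<\Gamma_c$,
$$
q_{W+2}^2\ge m^*(\Gamma')^2-\frac C{\Gamma'-\Gamma}\Big(2^{-\kappa k}+2^{(\alpha-D)k}W^{-\nu}\Big).
$$
Choose the largest $k\ge0$ with $2^{(\alpha-D+\kappa)k}\le W^\nu$. Both terms in the parentheses are then at most $2^\kappa W^{-2\gamma}$, which proves (3.6). Since $q_{W+2}\ge0$, it follows that
$$
q_{W+2}\ge m^*(\Gamma')-C(\Gamma'-\Gamma)^{-1/2}W^{-\gamma}. \tag{3.8}
$$

*Step 3: conclusion.* Suppose $|\ell(x)|\ge4$, and take $W=\lfloor|\ell(x)|\rfloor-3\ge(1+|\ell(x)|)/6$. If $\ell(x)>0$, then (3.3) and Lemma 3.3(i) give $\omega(\sigma_x)\ge m^-(x)\ge q_{W+2}$. If $\ell(x)<0$, then (3.3) and both parts of Lemma 3.3 give
$$
-\omega(\sigma_x)\ge-m^+(x)\ge m^-(-x-e_d)\ge q_{W+2}.
$$
In both cases (3.1) follows from (3.8). For $|\ell(x)|<4$, enlarge $C$ so that the right side of (3.1) is at most $-1$. The constants do not depend on $K$, so (3.1) passes to Dobrushin states. ∎

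Write $m^*(\Gamma+)=\lim_{\Gamma'\downarrow\Gamma}m^*(\Gamma')$. This number is positive for every $\Gamma<\Gamma_c$. By monotonicity it equals $m^*(\Gamma)$ for all but countably many $\Gamma$.

**Corollary 3.5.** *Assume (1.1) and let $0<\Gamma<\Gamma_c$.*

*(i) Every Dobrushin state $\omega$ of slope $u$ satisfies*
$$
0<m^*(\Gamma+)\le\liminf_{|\ell(x)|\to\infty}\eta_x\,\omega(\sigma_x)\le\limsup_{|\ell(x)|\to\infty}\eta_x\,\omega(\sigma_x)\le m^*(\Gamma).
$$
*It is not invariant under any translation $z$ with $\ell(z)\ne0$.*

*(ii) There are uncountably many pure ground states with pairwise inequivalent GNS representations.*

*Proof.* (i) The lower bound follows from (3.1). By (FKG) and spin-flip symmetry, $|\omega(\sigma_x)|\le\langle\sigma_x\rangle^+_\Delta$ for every finite $\Delta\ni x$, which gives the upper bound. If $\ell(z)\ne0$, then $\omega(\sigma_{jz})$ and $\omega(\sigma_{-jz})$ have opposite signs for large $j$.

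(ii) We use two standard facts. First, the ground states form a weak\* compact face of the state space, so their extreme points are pure states [BR, Theorem 5.3.37]. The algebra is separable, so by Choquet's theorem every ground state is the barycenter of a probability measure on pure ground states. Second, by Kadison's transitivity theorem, equivalent pure states are related by a unitary element of the algebra.

Call two pure ground states $\varphi,\varphi'$ *asymptotic* if $\varphi(\sigma_x)-\varphi'(\sigma_x)\to0$ as $|x|\to\infty$. This is an equivalence relation with Borel classes. Since $\|[U,\sigma_x]\|\to0$ for every quasilocal $U$, equivalent pure states are asymptotic. It therefore suffices to show that there are uncountably many asymptotic classes.

Suppose there are only countably many, with representatives $\varphi_i$. For each slope $u$ choose a Dobrushin state $\omega^u$ and a representing measure, and let $\mu^u_i$ be the mass it gives to the $i$-th class. By dominated convergence,
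$$
\omega^u(\sigma_x)-\sum_i\mu^u_i\,\varphi_i(\sigma_x)\to0\qquad\text{as }|x|\to\infty .
$$
For $u\ne u'$ there is a sequence of sites whose heights tend to $+\infty$ for the slope $u$ and to $-\infty$ for the slope $u'$. Part (i) then gives
$$
\sum_i|\mu^u_i-\mu^{u'}_i|\ge2m^*(\Gamma+)>0 .
$$
An uncountable family with this property contradicts the separability of $\ell^1$. ∎

## 4. Conclusion and Further Research

For $d<\alpha<3(d-1)$, zero-point motion does not roughen the interface in any direction, anywhere in the ordered phase. The proof compares two estimates. The squared magnetization of a block is large under every boundary condition, while its variance is small, because two large disagreement clusters would persist long enough to be joined by a long bond.

Several questions are left open. For $d=2$, the heuristic argument of Section 2 suggests that rigidity in all directions fails once $\alpha\ge3$, so that our range would be optimal. We do not prove this. For $d\ge3$, the arguments of [FW, Fr] suggest rigidity for faster decay as well. Our method uses only bonds of length comparable to each scale, and it does not reach the exponent $\alpha=6$ in $d=3$ or nearest-neighbor couplings.

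We took the lateral size of the slab to infinity before its thickness, and we have not treated other sequences of volumes. It would also be interesting to decide whether the Dobrushin states are pure, and to describe their low-lying excitations at irrational slopes.
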